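\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\title{Exponents of holonomic $q$-difference systems in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\theoremstyle{plain}\newtheorem{prop}{Proposition}\newtheorem{thm}{Theorem}
\theoremstyle{remark}\newtheorem{exa}{\rm\bf Example}
\theoremstyle{definition}\newtheorem{dfn}{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ini}{\mathrm{in}}
\maketitle

\begin{abstract}
We address the problem of a monodromy theorem for $q$-difference systems in
several variables. First, we attach to an arbitrary holonomic module over a
quantum torus a group of exponents and prove that it has finite rank. Next we
show that this group controls the singularities of the system, that it does not
grow under products, restrictions and summations, and that it is generated by
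the exponents of one-variable reductions. This is a $q$-analogue of Kashiwara's
theory of quasi-unipotent sheaves. It applies to the colored Jones function of a
link with any number of components.
\end{abstract}
\hspace{0.9 cm}{\it Keywords:} $q$-holonomic modules, quantum torus, quasi-unipotence

\section{Introduction}
Holonomic systems of $q$-difference equations govern basic hypergeometric sums
\cite{WZ} and quantum invariants of links \cite{GL}. They are modules over the
quantum torus $\T$ with invertible generators $x_1,\dots,x_n,y_1,\dots,y_n$,
which act on functions on $\Z^n$ by
\begin{equation}
(x_if)(k)=q^{k_i}f(k),\qquad (y_if)(k)=f(k+\epsilon_i).
\label{action}
\end{equation}
Holonomicity is preserved by products, restrictions and summations
\cite{S2,GL2}. In the differential theory one knows what happens to the local
exponents as well. By Kashiwara \cite{Ka}, quasi-unipotence of a constructible
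sheaf is a condition along curves and is preserved by inverse and proper direct
images. By Sabbah \cite{S1}, Bernstein equations in several variables hold with
products of linear forms as coefficients.

For $q$-difference equations in one variable the local exponents are the roots
of the edge polynomials of a Newton polygon. Garoufalidis, Radchenko and Wheeler
\cite[Definition 2.1]{GRW} call a module quasi-unipotent if these roots lie in
$\Gamma_0=\mu_\infty q^{\mathbb Q}$, and they record the conjecture that the
modules arising in quantum topology have this property. Its classical
counterpart is the root of unity theorem for the $A$-polynomial \cite{CCGLS}.
In several variables there is no Newton polygon, and we know of no result on the
behaviour of exponents under the operations, none of which is proper.

In this article we build such a theory for all holonomic modules. For a monomial
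$e^v\in\T$ and an element $m$ of a holonomic module $M$ there is a relation
$$
b(e^v)\,m=\mbox{terms of negative degree applied to }m,
$$
where the degree is the one in which the centralizer of $e^v$ has degree zero.
Let $\Gamma(M)$ be the smallest group that is closed under extraction of roots
and contains $q$ and the roots of all the minimal polynomials $b$. We prove the
following.
\begin{enumerate}
\item[(A)] The group $\Gamma(M)$ has finite rank.
\item[(B)] Let $K[\Lambda]$ be any maximal commutative subtorus of $\T$. After
finitely many families of binomials $e^\lambda-q^j\gamma$ are inverted, with
$\lambda\in\Lambda$, $\gamma\in\Gamma(M)$ and $j$ running over $\Z$, the module
$M$ becomes a projective module of finite rank over the localized subtorus.
\item[(C)] Subquotients, extensions, external products, restrictions and
summations create no new exponents.
\item[(D)] The group $\Gamma(M)$ is generated by the exponents of the reductions
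of $M$ to one variable.
\end{enumerate}

The material is arranged in the following way. Section \ref{prelim} fixes
notation and constructs a Gr\"obner fan, after \cite{MR}. Section \ref{expo}
defines $\Gamma(M)$ and proves (A). Section \ref{redu} contains a finiteness
statement from which (B), (C) and (D) follow. Its proof uses the descent on a
Euclidean norm of Bieri and Strebel \cite{BS}, whose geometric invariant was
carried over to quantum tori by Brookes and Groves \cite{BG}. We combine the
descent with truncation by a $b$-function, as in the algorithms of Oaku and
Takayama \cite{OT}. The direction of descent is chosen so that the
$b$-function is always evaluated far from its roots, and this replaces
properness. In Section \ref{topo} we show that $\Gamma(M)=\Gamma_0$ for
everything built from $q$-factorials by the operations, in any number of
variables. This gives the several-variable form of the conjecture in \cite{GRW}
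for invariants defined by finite state sums. Modules not known to arise in this
way, such as skein modules of $3$-manifolds, are not treated.

\section{Preliminaries}\label{prelim}
Let $K$ be an algebraically closed field and let $q\in K^\times$ be of infinite
order. Fix $q^{1/2}$. Let $L$ be a lattice of rank $2n$ with a unimodular
alternating form $\langle\ ,\ \rangle$. The quantum torus $\T=\T(L)$ has the
basis $e^a$, $a\in L$, with
$$
e^ae^b=q^{\langle a,b\rangle/2}e^{a+b},\qquad\mbox{so that}\qquad
e^ae^b=q^{\langle a,b\rangle}e^be^a .
$$
The algebra in (\ref{action}) is of this form, with
$e^{(\alpha,\beta)}=q^{\alpha\cdot\beta/2}x^\alpha y^\beta$. For a sublattice
$L_1$ we write $\T(L_1)$ for the span of its monomials. It is a noetherian ring,
and we denote it by $K[L_1]$ when $L_1$ is isotropic. A saturated isotropic
sublattice of rank $n$ is called Lagrangian.

Let $z_1,\dots,z_{2n}$ be the monomials of a basis of $L$, and let $F_d$ be the
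span of the products of at most $d$ of the $z_i^{\pm1}$. A finitely generated
left module $M$ is {\it holonomic} if $\dim F_dm=O(d^n)$ for all $m\in M$. This
does not depend on the basis. We need two known results.

\begin{thm}[Bernstein inequality, \cite{MP,S2}]\label{bern}
Over any field containing $q^{1/2}$, a nonzero finitely generated $\T(L)$-module
has Gelfand--Kirillov dimension at least $n$. In particular, for $m\ne0$ the
function $\dim F_dm$ is not $O(d^{n-1})$.
\end{thm}

\begin{thm}[\cite{Ma}]\label{macl}
In a polynomial ring in finitely many variables, a set of monomial ideals none
of which contains another is finite.
\end{thm}

Each $u\in L_\R=L\otimes\R$ defines a grading $\deg_ue^a=\langle u,a\rangle$.
We denote by $\T_{u<0}$ and $\T_{u\le k}$ the spans of the monomials of the
indicated degrees, and by $\ini_uP$ the part of highest degree of $P\in\T$. For
a left ideal $J$, the span $\ini_uJ$ of the elements $\ini_uP$, $P\in J$, is a
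$\deg_u$-homogeneous left ideal. Every nonzero homogeneous element of it is
itself an initial form. Hence, if $J$ is the annihilator of $m$ and $P$ is
homogeneous of degree zero, then
\begin{equation}
P\in\ini_uJ\quad\Longleftrightarrow\quad Pm\in\T_{u<0}\,m .
\label{inrel}
\end{equation}
We close the section with the fact that lets us pass from real directions to
rational ones. A {\it face} of a finite arrangement of linear hyperplanes is a
nonempty set on which each defining linear form has a constant sign $+$, $-$ or
$0$.

\begin{prop}\label{fan}
For every left ideal $J\subset\T$ there is a finite arrangement of rational
hyperplanes in $L_\R$, with $\{0\}$ as a face, such that $\ini_uJ$ depends only
on the face containing $u$.
\end{prop}
\begin{proof}
Let $A_d$ be the span of the products of at most $d$ of the $z_i$, and put
$J_d=J\cap A_d$. The algebra $\tilde A=\bigoplus_dA_d\xi^d$ is a polynomial ring
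in the skew-commuting variables $\xi,z_1\xi,\dots,z_{2n}\xi$. It contains the
graded left ideal $\tilde J_u=\bigoplus_d\ini_u(J_d)\xi^d$, whose Hilbert
function $d\mapsto\dim J_d$ does not depend on $u$.

The leading monomials of $\tilde J_u$ for the lexicographic order span a
monomial ideal with the same Hilbert function. Monomial left ideals of $\tilde
A$ correspond to monomial ideals of the commutative polynomial ring, so by
Theorem \ref{macl} only finitely many of them occur. They are all generated in
degrees at most some $D\ge1$. Therefore every $\tilde J_u$ is generated in
degrees at most $D$.

The map $\ini_u$ on $A_D$ depends only on the signs of $\langle u,a-a'\rangle$
for $e^a,e^{a'}\in A_D$, and these linear forms define the arrangement. Finally,
every element of $J$ is moved into some $J_d$ by a monomial, so $\ini_uJ$ is
generated by the image of $\tilde J_u$ under $\xi\mapsto1$.
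\end{proof}

\section{The group of exponents}\label{expo}
We call a subgroup $\Gamma\subset K^\times$ {\it admissible} if it contains $q$
and all roots of its own elements. The smallest such group is $\Gamma_0$. A
{\it $\Gamma$-polynomial} is a nonzero polynomial all of whose roots lie in
$\Gamma$. Nonzero constants are allowed.

For a primitive $v\in L$ let $S_v$ be the set of all $b(e^v)$, with $b$ a
$\Gamma$-polynomial. It is central in $\T(v^\perp)$ and stable under conjugation
by monomials, hence an Ore set in $\T$. We also choose $w\in L$ with $\langle
v,w\rangle=1$ and put
\begin{equation}
t=e^w,\qquad L'=\{v,w\}^\perp,\qquad\mbox{so that}\qquad
\T(v^\perp)=K[e^{\pm v}]\otimes\T(L').
\label{split}
\end{equation}

\begin{prop}\label{equiv}
Let $M$ be generated by $m_1,\dots,m_s$ and let $\Gamma$ be admissible. The
following conditions are equivalent.
\begin{enumerate}
\item[\rm(a)] For every $m\in M$ and every nonzero $v\in L$ there is a
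$\Gamma$-polynomial $b$ with $b(e^v)m\in\T_{v<0}\,m$.
\item[\rm(b)] For every primitive $v$ there is a $\Gamma$-polynomial $b$ with
$b(e^v)m_i\in\sum_j\T_{v<0}\,m_j$ for all $i$.
\item[\rm(c)] For every primitive $v$ the module $S_v^{-1}M$ is finitely
generated over $R_v=S_v^{-1}\T(v^\perp)$.
\end{enumerate}
\end{prop}
\begin{proof}
A $\Gamma$-polynomial in $e^{kv}$, $k\geq1$, is a $\Gamma$-polynomial in $e^v$,
and every $\Gamma$-polynomial in $e^v$ divides one in $e^{kv}$. So in (a) we may
take $v$ primitive. Multiplying the polynomials for $m_1,\dots,m_s$ shows that
(a) implies (b).

We have $S_v^{-1}\T=\bigoplus_jR_vt^j$, and $t$ normalizes $R_v$. Assume (b) and
put $U=\sum_iR_vm_i$. The relations for $v$ and $-v$ give, for some $d$,
$$
U\subset t^{-1}U+\dots+t^{-d}U,\qquad U\subset tU+\dots+t^dU .
$$
Hence $S_v^{-1}M=\sum_{|j|\le d}t^jU$, which proves (c).

Assume (c). Since $R_v$ is noetherian, the chain of submodules
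$\sum_{j<k}R_vt^jm$ stabilizes. Thus $t^km\in\sum_{j<k}R_vt^jm$ for some $k$.
Multiplying by $t^{-k}$ and clearing denominators we obtain (a).
\end{proof}

\begin{dfn}
If these conditions hold, we say that $M$ {\it has exponents in} $\Gamma$.
Suppose that $M$ has exponents in $K^\times$. For given $m$ and $v$, the Laurent
polynomials $b$ with $b(e^v)m\in\T_{v<0}\,m$ form a nonzero ideal. We denote by
$\Gamma(M)$ the admissible group generated by the nonzero roots of the
generators of all these ideals. Thus $M$ has exponents in $\Gamma$ exactly when
$\Gamma(M)\subset\Gamma$. We call $M$ {\it quasi-unipotent} if
$\Gamma(M)=\Gamma_0$.
\end{dfn}

For generators $m_i$ of $M$ and a primitive $v$, put
\begin{equation}
V_k=\sum_i\T_{v\le k}\,m_i,\qquad G=V_0/V_{-1}.
\label{filtr}
\end{equation}
Then $G$ is a finitely generated $\T(v^\perp)$-module, and $t^k$ maps $G$
bijectively onto $V_k/V_{k-1}$. The next statement is the usual existence of
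$b$-functions (compare \cite{S2}), in the form that we need.

\begin{prop}\label{bfun}
If $M$ is holonomic, then $G$ is annihilated by a nonzero polynomial in $e^v$
and is a holonomic $\T(L')$-module. In particular $M$ has exponents in
$K^\times$.
\end{prop}
\begin{proof}
Let $g\in G$ be the class of $m\in V_0$, and let $F'_d$ be the filtration of
$\T(L')$. Suppose that no nonzero polynomial in $e^v$ kills $g$. Then $g$
generates a nonzero module over the quantum torus of $L'$ with coefficients in
the field $K(e^v)$. Choose monomials $P_1,\dots,P_h\in F'_d$ such that the
$P_ig$ form a basis of $K(e^v)F'_dg$. The elements
$$
t^ke^{jv}P_im,\qquad 0\le j,k<d,\quad 1\le i\le h,
$$
are linearly independent over $K$, as one sees in the quotients $V_k/V_{k-1}$.
So $d^2h=O(d^n)$. This contradicts Theorem \ref{bern} for $L'$, which has rank
$2(n-1)$.

Since $e^v$ is central in $\T(v^\perp)$, a single nonzero polynomial in $e^v$
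kills $G$. This is condition (b), and it shows that $G$ is finitely generated
over $\T(L')$. The same count with the elements $t^kP_im$, where the $P_ig$ now
form a $K$-basis of $F'_dg$, gives $\dim F'_dg=O(d^{n-1})$.
\end{proof}

Now we can prove (A). For a face $\sigma$ of the arrangement of Proposition
\ref{fan} we write $J_\sigma$ for the corresponding initial ideal.

\begin{prop}\label{rank}
Let $M$ have exponents in $K^\times$. Then $\Gamma(M)\otimes\mathbb Q$ is finite
dimensional. Moreover, if $J$ is the annihilator of an element of $M$ and
$J_\sigma\ne\T$, then the linear span of $\sigma$ is isotropic.
\end{prop}
\begin{proof}
By Proposition \ref{equiv} we may assume $M=\T/J$, and only the generator has to
be considered. Let $\sigma\ne\{0\}$ be a face. Choose $v_1,\dots,v_s\in
\sigma\cap L$ spanning its linear span. By (\ref{inrel}) there are
$K^\times$-polynomials $b_i$ with $b_i(e^{v_i})\in J_\sigma$.

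The ideal $J_\sigma$ is homogeneous for each $\deg_{v_j}$. If $\langle
v_j,v_i\rangle\ne0$, the monomials of $b_i(e^{v_i})$ have different
$\deg_{v_j}$-degrees. Then $J_\sigma$ contains a monomial and equals $\T$. This
proves the second claim.

If $J_\sigma=\T$, we can take $b=1$ for all $v\in\sigma\cap L$. Otherwise the
$e^{v_i}$ commute. For $v\in\sigma\cap L$ write $kv=\sum k_iv_i$ with integers
$k\geq1$ and $k_i$. The commutative algebra
$K[T_1^{\pm1},\dots,T_s^{\pm1}]/(b_1(T_1),\dots,b_s(T_s))$ is finite
dimensional, and the eigenvalues of $\prod T_i^{k_i}$ on it are monomials in the
roots of the $b_i$. So $J_\sigma$ contains a polynomial in $e^{kv}$ with such
roots. As there are finitely many faces, $\Gamma(M)$ lies in the admissible
group generated by finitely many elements.
\end{proof}

\begin{exa}\label{one}
Let $n=1$ and let $v$ be primitive. For $0\ne P\in\T$ we have
$\ini_vP=e^ab_P(e^v)$, where $b_P(0)\ne0$. Here $b_P$ is a constant or an edge
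polynomial of the Newton polygon of $P$. So $\T/J$ has exponents in $\Gamma$ as
soon as $J$ contains an operator all of whose edge polynomials are
$\Gamma$-polynomials.

Conversely, let $\T/J$ have exponents in $\Gamma$, and let $P\in\T$ be the
minimal operator, that is, a generator of the left ideal $K(x)[y^{\pm1}]J$. Take
$Q\in J$ with $\ini_vQ=b(e^v)$ for a $\Gamma$-polynomial $b$. Then $d(x)Q=Q'P$
for some nonzero polynomial $d$ and some $Q'\in\T$. If $e^v\ne x^{\pm1}$, then
$\ini_vd(x)$ is a monomial, and comparing initial forms shows that $b_P$ divides
$b$. Thus a quasi-unipotent module in our sense is quasi-unipotent in the sense
of \cite{GRW}.
\end{exa}

\section{Reduction and the test on curves}\label{redu}
Let $I\subset L$ be a saturated isotropic sublattice and let $\chi:I\to
K^\times$ be a character. Choose a complement, $I^\perp=I\oplus\bar L$. The
lattice $\bar L$ is unimodular. The {\it reduction}
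$$
M_{I,\chi}=M\Big/\sum_{i\in I}(e^i-\chi(i))M
$$
is a module over $\T(I^\perp)$ on which $e^i$ acts by $\chi(i)$. We regard it as
a $\T(\bar L)$-module. For the action (\ref{action}), the quotient by
$(x_n-1)M$ corresponds to restriction to $k_n=0$, and the quotient by $(y_n-1)M$
to summation over $k_n$. All the remaining results rest on the following one.

\begin{prop}\label{main}
Let $M$ have exponents in $\Gamma$, let $\chi(I)\subset\Gamma$, and put
$N=M_{I,\chi}$. Let $\bar\Lambda\subset\bar L$ be an isotropic sublattice, with
orthogonal $\bar\Lambda^\perp$ in $\bar L$. There is a finite set $B$ of pairs
$(\lambda,\gamma)$, with $0\ne\lambda\in\bar\Lambda$ and $\gamma\in\Gamma$,
having the following property. If $S$ is the multiplicative set generated by the
binomials
$$
e^\lambda-q^j\gamma,\qquad(\lambda,\gamma)\in B,\quad j\in\Z,
$$
then $S^{-1}N$ is finitely generated over $S^{-1}\T(\bar\Lambda^\perp)$.

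The set $B$ can be taken empty if $I=0$ and $M$ has generators whose
annihilators $J$ satisfy $\ini_uJ=\T$ for all nonzero
$u\in\bar\Lambda\otimes\R$.
\end{prop}
\begin{proof}
Reduction is right exact, so we may assume that $M=\T m$. Let $J$ be the
annihilator of $m$. Put $\Lambda=I\oplus\bar\Lambda$ and $E=\Lambda\otimes\R$.
We may assume $E\ne0$. Fix a Euclidean product $(\ ,\ )$ on $E$ and define
$\pi:L\to E$ by
$$
(u,\pi(a))=\langle u,a\rangle\qquad\mbox{for all }u\in E .
$$
The image of $\pi$ is a lattice in $E$, and its kernel is
$\Lambda^\perp=I\oplus\bar\Lambda^\perp$.

Let $u\in E$ be a unit vector and let $\sigma$ be the face of Proposition
\ref{fan} containing it. Rational points are dense in $\sigma\cap E$, so there
is $v\in\sigma\cap\Lambda$ with $(u,v)>0$. For some $\Gamma$-polynomial $b$ we
have $b(e^v)\in\ini_vJ=\ini_uJ$. Since $\Lambda$ is isotropic, $b(e^v)$ has
$\deg_u$-degree zero. So (\ref{inrel}) gives a relation
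\begin{equation}
b(e^v)\,m=\sum_{c\in C}\beta_c\,e^cm,\qquad\beta_c\in K,
\label{rel}
\end{equation}
where $C$ is finite and $(u,\pi(c))<0$ for all $c\in C$.

These strict inequalities persist near $u$. By compactness of the sphere we
obtain a finite list of relations (\ref{rel}) and a number $\varepsilon>0$ such
that, for every unit vector $u\in E$, some relation of the list satisfies
\begin{equation}
(u,v)\ge\varepsilon,\qquad(u,\pi(c))\le-\varepsilon\quad\mbox{for all }c\in C .
\label{ineq}
\end{equation}
For each relation of the list write $v=i+\bar v$, with $i\in I$ and $\bar
v\in\bar\Lambda$. Let $B$ consist of the pairs $(\bar v,\gamma/\chi(i))$, where
$\bar v\ne0$ and $\gamma$ is a root of $b$. Under the last hypothesis of the
proposition we can take $b=1$ throughout, and then $B$ is empty.

Now let $a\in L$, and suppose that $\rho=|\pi(a)|$ is large. Take a relation
satisfying (\ref{ineq}) for $u=\pi(a)/\rho$ and multiply it on the left by
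$e^a$. Writing square brackets for classes in $N$, we get
\begin{equation}
b\bigl(q^{-j}\chi(i)e^{\bar v}\bigr)\,[e^am]=\sum_{c\in C}\beta'_c\,[e^{a+c}m],
\qquad j=\langle v,a\rangle=\rho\,(u,v)\ge\varepsilon\rho ,
\label{step}
\end{equation}
with $\beta'_c\in K$. We claim that the coefficient on the left is invertible in
$S^{-1}K[\bar\Lambda]$. If $\bar v\ne0$, it is a nonzero scalar times an element
of $S$. If $\bar v=0$, it is the scalar $b(q^{-j}\chi(i))$. Since $q$ has
infinite order, this scalar vanishes for only finitely many $j$, so it is
nonzero for large $\rho$.

On the right of (\ref{step}) we have
$$
|\pi(a+c)|^2\le\rho^2-2\varepsilon\rho+|\pi(c)|^2<\rho^2
$$
for large $\rho$. As the list of relations is finite, there is a single $\rho_0$
such that both conclusions hold whenever $\rho>\rho_0$.

By induction on the norm, which takes a discrete set of values on $\pi(L)$, the
module $S^{-1}N$ is spanned over $S^{-1}K[\bar\Lambda]$ by the classes $[e^am]$
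with $|\pi(a)|\le\rho_0$. These vectors $a$ lie in finitely many cosets of
$\Lambda^\perp$. For $d\in\Lambda^\perp$ the class $[e^{d+a}m]$ is a scalar
multiple of $e^d[e^am]$, and $\T(\Lambda^\perp)$ acts on $N$ through
$\T(\bar\Lambda^\perp)$. So one representative from each coset suffices to
generate $S^{-1}N$.
\end{proof}

The case $I=0$ gives (B), together with a converse of Proposition \ref{bfun}.

\begin{prop}\label{proj}
Let $M$ have exponents in $\Gamma$.
\begin{enumerate}
\item[\rm(1)] For every Lagrangian $\Lambda$, and $S$ as in Proposition
\ref{main} with $I=0$ and $\bar\Lambda=\Lambda$, the module $S^{-1}M$ is
projective of finite rank over $S^{-1}K[\Lambda]$.
\item[\rm(2)] For some Lagrangian $\Lambda$ the module $M$ itself is projective
of finite rank over $K[\Lambda]$.
\item[\rm(3)] The module $M$ is holonomic.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Since $\Lambda^\perp=\Lambda$, finite generation is given by Proposition
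\ref{main}. Each monomial $e^a$ acts on $S^{-1}M$ semilinearly for the
automorphism $e^\lambda\mapsto q^{\langle a,\lambda\rangle}e^\lambda$. So the
Fitting ideals of $S^{-1}M$ are invariant under these automorphisms. The
characters $a\mapsto q^{\langle a,\lambda\rangle}$ are distinct for distinct
$\lambda$, so a nonzero invariant ideal of $K[\Lambda]$ contains a monomial.
Hence every Fitting ideal is $0$ or the whole ring, and the module is
projective.

(2) Consider the annihilators $J$ of a finite set of generators. By Proposition
\ref{rank}, the faces with $J_\sigma\ne\T$ span finitely many isotropic
subspaces. The Lagrangian subspaces meeting each of them only in $0$ form a
nonempty Zariski open subset of the Lagrangian Grassmannian, and this subset has
a rational point. For the corresponding $\Lambda$ the set $B$ is empty, and (1)
applies with $S=\{1\}$.

(3) Take $\Lambda$ as in (2) and generators $m_i$ of $M$ over $K[\Lambda]$. The
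operators $z_j^{\pm1}$ commute with the monomials of $K[\Lambda]$ up to scalars,
and they send each $m_i$ to a $K[\Lambda]$-combination of the $m_l$. So for
every $m$ the space $F_dm$ consists of combinations of the $m_i$ whose
coefficients are Laurent polynomials of degree $O(d)$ in $n$ variables. Its
dimension is $O(d^n)$.
\end{proof}

Thus the modules with exponents in $K^\times$ are exactly the holonomic ones. We
turn to (C).

\begin{prop}\label{oper}
For every admissible $\Gamma$, the class of modules with exponents in $\Gamma$
is closed under the following operations:
\begin{enumerate}
\item[\rm(1)] submodules, quotients and extensions;
\item[\rm(2)] twists by the automorphisms $e^a\mapsto\eta(a)e^{ga}$, where $g\in
Sp(L)$ and $\eta:L\to\Gamma$ is a character;
\item[\rm(3)] external products $M_1\otimes_KM_2$;
\item[\rm(4)] reductions $M_{I,\chi}$ with $\chi(I)\subset\Gamma$.
\end{enumerate}
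\end{prop}
\begin{proof}
(1) follows from condition (c) of Proposition \ref{equiv}, because localization
is exact and the rings $\T$ and $R_v$ are noetherian. (2) is clear from
condition (a).

(3) It suffices to treat a generator $m_1\otimes m_2$. Let $J$ be its
annihilator and let $v=(v_1,v_2)$. If one of the $v_i$ is zero, we use the
relation for the other factor. Otherwise $\ini_vJ$ contains the commuting
elements $b_1(e^{v_1})$ and $b_2(e^{v_2})$, for some $\Gamma$-polynomials $b_1$
and $b_2$. The ideal that they generate in $K[e^{\pm v_1},e^{\pm v_2}]$ contains
a polynomial in $e^v=e^{v_1}e^{v_2}$ whose roots are products of a root of $b_1$
and a root of $b_2$.

(4) Proposition \ref{main} with $\bar\Lambda=0$ shows that $M_{I,\chi}$ is
finitely generated. Now apply it with $\bar\Lambda=\Z\bar v$, for a primitive
$\bar v\in\bar L$. Since $\Gamma$ is admissible, each binomial in $S$ is a
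monomial times a $\Gamma$-polynomial in $e^{\bar v}$. This gives condition (c).
\end{proof}

It remains to prove (D), which says that no exponent is lost on all curves at
once.

\begin{prop}\label{curve}
Let $M$ be holonomic and $n\geq1$. Then $\Gamma(M)$ is the admissible group
generated by the groups $\Gamma(M_{I,1})$, where $I$ runs over the saturated
isotropic sublattices of rank $n-1$. In particular, $M$ is quasi-unipotent if
and only if all these one-variable modules are.
\end{prop}
\begin{proof}
One inclusion is Proposition \ref{oper}(4). For the other, fix a primitive $v$
and use the notation (\ref{split}) and (\ref{filtr}). By condition (b) it is
enough to find $I$ such that all eigenvalues of $e^v$ on $G$ lie in
$\Gamma(M_{I,1})$.

By Propositions \ref{bfun} and \ref{proj}(2), there is a Lagrangian $I\subset
L'$ such that $G$ is projective of finite rank over $K[I]$. Let $\mathfrak
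a\subset K[I]$ be the ideal generated by the elements $e^i-1$. Then
$N=M/\mathfrak aM=M_{I,1}$ is a module over the torus of $\bar L=\Z v\oplus\Z
w$. Let $\bar V_k$ be the image of $V_k$ in $N$.

The element $t$ commutes with $K[I]$, so each $V_k/V_{k-1}$ is isomorphic to $G$
as a $K[I]$-module. Hence $M/V_0$ is flat over $K[I]$, and the map
$V_0/\mathfrak aV_0\to N$ is injective. It follows that
$$
\bar V_0/\bar V_{-1}\cong G/\mathfrak aG .
$$

For every $\bar m\in\bar V_0$ there is a $\Gamma(N)$-polynomial $b$ with
$$
b(e^v)\bar m\in\T(\bar L)_{v<0}\,\bar m\subset\bar V_{-1}.
$$
So all eigenvalues of $e^v$ on $G/\mathfrak aG$ lie in $\Gamma(N)$. On the other
hand, each nonzero generalized eigenspace $G_\mu$ of $e^v$ is a direct summand
of the $K[I]$-module $G$. It is therefore projective of positive rank over the
domain $K[I]$, and $G_\mu/\mathfrak aG_\mu\ne0$. Thus $\mu\in\Gamma(N)$.
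\end{proof}

\section{State sums and quantum topology}\label{topo}
We say that a function $f:\Z^n\to K$ has exponents in $\Gamma$ if the module $\T
f$ does, for the action (\ref{action}). We write
$(\gamma q;q)_k=(1-\gamma q)\cdots(1-\gamma q^k)$ for $k\ge0$. Both this
function and its reciprocal are extended by zero to $k<0$, and the reciprocal is
used only when no factor vanishes.

\begin{prop}\label{func}
The class of functions with exponents in $\Gamma$ is closed under linear
combinations, products, and substitutions $f(k)\mapsto f(Ak+c)$ with any integer
matrix $A$ and integer vector $c$. It is closed under summation over one
variable, provided that the sum is finite for each value of the other variables.
It contains the functions
$$
\gamma^k,\qquad q^{\pm k(k-1)/2},\qquad(\gamma q;q)_k^{\pm1}
\qquad(\gamma\in\Gamma).
$$
\end{prop}
\begin{proof}
The functions $\gamma^k$ and $q^{\pm k(k-1)/2}$ are killed by $y-\gamma$ and
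$y-x^{\pm1}$. The functions $(\gamma q;q)_k$ and $(\gamma q;q)_k^{-1}$ are
killed, respectively, by
$$
(1-qx)\bigl(y-1+\gamma qx\bigr)\qquad\mbox{and}\qquad
(1-qx)\bigl((1-\gamma qx)y-1\bigr).
$$
In every direction, the initial form of each factor is a monomial or a binomial
with coefficients in $\Gamma$. So Example \ref{one} applies.

Linear combinations, products $f(k)g(l)$ in separate variables and invertible
substitutions are covered by parts (1), (3) and (2) of Proposition \ref{oper}.

Let $M=\T f$. Restriction to $k_n=0$ commutes with the operators in the
remaining variables and kills $(x_n-1)M$. So the restricted function generates a
subquotient of a reduction of $M$ with $\chi=1$. The same holds for summation
over $k_n$, which is defined on all of $M$ and kills $(y_n-1)M$.

The function $f(Ak+c)$ is the restriction to $l=0$ of $f(l+Ak+c)$, and the latter
arises from $1^k\cdot f(l)$ by an invertible substitution. Finally, a product
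$f(k)g(k)$ arises from $f(k)g(l)$ by a substitution.
\end{proof}

By Proposition \ref{rank}, any finite set of holonomic functions has exponents
in one admissible group of finite rank. By Proposition \ref{func}, everything
obtained from them by these operations has exponents in that same group.

Now let $K=\overline{\mathbb Q(q)}$, and let $q$ be a fourth root of the
variable in which the colored Jones polynomial is written in \cite{GL}. This
change of variable does not affect $\Gamma_0$. For a framed link $\mathcal L$
with $n$ components, let $J_{\mathcal L}(k_1,\dots,k_n)$ be its colored Jones
function, extended by zero outside the set of positive colors.

\begin{prop}\label{links}
For every link $\mathcal L$ the module $\T J_{\mathcal L}$ is quasi-unipotent,
and so are all its reductions with characters valued in $\Gamma_0$.

Moreover, there are a finite set $W\subset\Z^n$ and a finite set $B$ of pairs
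$(\alpha,\gamma)$, with $0\ne\alpha\in\Z^n$ and $\gamma\in\mu_\infty q^{\mathbb
Q}$, such that for every $\beta\in\Z^n$ there is a recursion
$$
D_\beta(q^k)\,J_{\mathcal L}(k+\beta)=
\sum_{\beta'\in W}P_{\beta,\beta'}(q^k)\,J_{\mathcal L}(k+\beta'),
\qquad k\in\Z^n .
$$
Here the $P_{\beta,\beta'}$ are Laurent polynomials, and $D_\beta(x)$ is a
product of binomials $x^\alpha-q^j\gamma$ with $(\alpha,\gamma)\in B$ and
$j\in\Z$.
\end{prop}
\begin{proof}
The $R$-matrix state sum \cite{GL} expresses $J_{\mathcal L}(k)$ as a sum over
integer states. The states range over a set cut out by linear inequalities,
which is finite for each $k$. Each summand is a product of a sign with linear
exponent, a power of $q$ with quadratic exponent, and factorials
$(q^4;q^4)_\ell^{\pm1}$ of integral affine forms $\ell$ in the colors and the
states.

All these factors come from the list in Proposition \ref{func}, with
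$\Gamma=\Gamma_0$. Indeed, we have
$$
(q^4;q^4)_\ell=\prod_{\zeta^4=1}(\zeta q;q)_\ell,\qquad
\ell\ell'=\binom{\ell+\ell'}{2}-\binom{\ell}{2}-\binom{\ell'}{2},
$$
and the indicator function of $\ell\ge0$ is $(q;q)_\ell\cdot(q;q)_\ell^{-1}$. So
$J_{\mathcal L}$ has exponents in $\Gamma_0$. The claim about reductions is
Proposition \ref{oper}(4).

For the recursion, apply Proposition \ref{main} with $I=0$ to the Lagrangian
generated by $x_1,\dots,x_n$. The localized module is generated by finitely many
shifts $y^{\beta'}J_{\mathcal L}$, $\beta'\in W$. Expressing $y^\beta
J_{\mathcal L}$ through them and clearing denominators gives the formula.
\end{proof}

The same finiteness holds over every other Lagrangian, for instance the one
given by an arbitrary choice of a slope on each boundary torus of the link
exterior.

\end{document}
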